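\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\cB}{\mathcal B}
\newcommand{\GH}{d_{\mathrm{GH}}}

\title{A uniform Pansu theorem\\ for vertex-transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

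\begin{abstract}
Let $X$ be a vertex-transitive graph whose ball volumes satisfy
$\beta(n)\le c_dn^{d+1}\beta(1)$ at a single radius $n$. We show that the radii $r\ge n$ split into at most $2+d(d-1)/2$ ranges. On each range, $\beta(r)$ is asymptotic to a monomial and the rescaled balls approach the unit ball of a single sub-Finsler Carnot group. The errors decay like a power away from the ends of the range, with constants depending only on $d$. The degree of growth falls at most $d$ times and rises in total by at most $(d-1)(d-2)/2$. Both bounds are optimal, and the largest possible number of rises has order $d^2$. For groups of step two with boundedly many generators, we obtain the optimal linear error for the volume. The proof traps the balls of $X$ between balls of quotients of a fixed Carnot group and uses tame geometry to prevent these models from oscillating.
\end{abstract}

\tableofcontents

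\section{Introduction}

In the standard Cayley graph of $\Z\times\Z/R\Z$, the number of vertices in a ball of radius $r$ is
\[
  2r^2\bigl(1+O(1/r)\bigr)\quad\text{for }1\le r\le R/2,
  \qquad
  2Rr\bigl(1+O(R/r)\bigr)\quad\text{for }r\ge R/2,
\]
uniformly in $R$. The graph resembles a normed plane well below the scale $R$ and a line well above it. Now let $X$ be any vertex-transitive graph, always assumed connected and locally finite. Write $B(r)$ for a closed ball of real radius $r$, and set
\[
  \beta(r):=|B(r)|.
\]
We ask whether a polynomial bound on $\beta$ at one radius forces a description of this kind at all larger radii, with constants independent of $X$.

For a fixed graph of polynomial growth, the theorems of Gromov, Trofimov and Pansu \cite{Gromov,Trofimov,Pansu} describe the last range. As $r\to\infty$, one has $\beta(r)\sim ar^q$, and $r^{-1}B(r)$ converges in the Gromov--Hausdorff distance $\GH$ to the unit ball $B_\G$ of a sub-Finsler Carnot group $\G$ of homogeneous dimension $q$. This does not say when the last range begins, and it is empty for finite graphs. Tao \cite{Tao} and Tessera and Tointon \cite{TT21,TT24} proved a uniform statement: $\beta$ agrees up to a bounded factor with a piecewise monomial function having boundedly many pieces.

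Two questions remain. The first is whether Pansu's asymptotics hold uniformly on each piece. A bounded factor leaves room for $\beta(r)/r^q$, and for the shape of the ball, to oscillate throughout a long range. Compactness does not exclude this, because it does not compare distant scales. The second question is how often the degree can change. The following theorem addresses both. We count the trivial group as a Carnot group.

\begin{maintheorem}
For every integer $d\ge1$ there are $c,C,\alpha>0$ with the following property. Let $X$ be a vertex-transitive graph with $\beta(n)\le cn^{d+1}\beta(1)$ for some integer $n\ge1$. Then there are scales
\[
  n=r_0<r_1<\dots<r_\ell<r_{\ell+1}=\infty,
  \qquad \ell\le1+\tfrac12d(d-1),
\]
numbers $a_j>0$, and sub-Finsler Carnot groups $\G_j$ of dimension at most $d$ and homogeneous dimension $q_j$, such that for $r_j\le r\le r_{j+1}$,
\begin{equation}\label{eq:main}
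  \left|\log\frac{\beta(r)}{a_jr^{q_j}}\right|
  +\GH\bigl(r^{-1}B(r),B_{\G_j}\bigr)
  \le C\left(\frac{r_j}r+\frac r{r_{j+1}}\right)^{\alpha}.
\end{equation}
Moreover,
\begin{equation}\label{eq:counts}
  \#\{j:q_{j+1}<q_j\}\le d,
  \qquad
  \sum_j\max(q_{j+1}-q_j,0)\le\tfrac12(d-1)(d-2).
\end{equation}
\end{maintheorem}

No bound on the valency is assumed. Theorem~\ref{thm:main} is a version under a doubling hypothesis at one scale. Theorem~\ref{thm:two} gives the volume estimate with $\alpha=1$ for step-two groups with boundedly many generators. Section~\ref{sec:examples} shows that both bounds in \eqref{eq:counts} are attained, and that the degree can rise on $(\frac1{36}+o(1))d^2$ separate occasions.

\subsection*{From graphs to a family of ideals}

Our strategy resembles that of Baudoin, Junn\'e and Tewodrose \cite{BJT}, whose work on mean value operators suggested the aim of excluding oscillation. To prove that certain moments of small sub-Riemannian balls converge, they trap the rescaled balls between those of a model determined by a finite jet. The models form a definable family, and tameness of that family forbids oscillation.

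Here the model is determined by an ideal $\m$ in the Lie algebra $\n$ of a fixed free nilpotent group $N$. In Section~\ref{sec:models} we trap the balls of $X$ between balls of $N/\exp\m$, where $\m$ is generated by the relations visible at the given scale. This ideal increases with the scale, so it changes only boundedly many times.

\subsection*{Excluding oscillation}

Rescaling $N/\exp\m$ by $1/r$ amounts to replacing $\m$ by its dilate $\delta_{1/r}\m$. These dilates form a semialgebraic curve of bounded degree in the variety of ideals. In Section~\ref{sec:tame} we show that the curve moves appreciably only near boundedly many scales. Between those scales, the \L ojasiewicz inequality places it near one graded ideal, which defines $\G_j$.

Unlike \cite{BJT}, we do not use tame integration. In arbitrary step we cannot assume that the model balls are definable, so we apply tameness to their parameters. In step two the relevant balls are themselves semialgebraic, and this gives the linear error.

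\subsection*{Literature}

For a fixed nilpotent group and generating set, Stoll \cite{Stoll} obtained a linear error in Pansu's theorem in step two, and Breuillard and Le Donne \cite{BLD} obtained a power saving in every step. Their constants depend on the Cayley graph. We do not improve their exponents for a fixed group.

The uniform theory rests on the structure theorem of Breuillard, Green and Tao \cite{BGT}. Breuillard and Tointon \cite{BT} deduced that doubling persists at larger scales, and Tao \cite{Tao} proved the piecewise monomial estimate for Cayley graphs. The closest work is that of Tessera and Tointon \cite{TT24}, from which we take the hypothesis of Theorem~A. They describe balls up to bounded factors by finitely many Lie models, obtain the optimal bound $1+d(d-1)/2$ on the degrees, and identify subsequential scaling limits as nilpotent Lie groups. They bound the number of rises of the degree by a cubic polynomial in $d$, and the number of falls by an unspecified function of $d$. We know of no earlier improvement of these counts, and of no uniform estimate like \eqref{eq:main}. That new relations appear at boundedly many scales was shown by Easo and Hutchcroft \cite{EH}; see also \cite{TT24}.

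On the continuous side, the function $w_\m$ below is a form of the volume polynomial of Nagel, Stein and Wainger \cite{NSW}. Limits of dilated subalgebras in a Grassmannian are used by Mohsen \cite{Mohsen} to describe tangent cones. Uniform doubling for nilpotent Lie groups is due to Eldredge, Gordina and Saloff-Coste \cite{EGS}, following Bi and Zhang \cite{BZ} in step two.

\section{Model groups and the trapping of balls}\label{sec:models}

We first study the quotients of a Carnot group, and then compare a graph with finitely many of them. From one occurrence to the next, $C$ may increase and $\alpha\in(0,1]$ may decrease.

\subsection{Quotients of a Carnot group}\label{sub:quotients}

Let $N$ be a Carnot group with Lie algebra $\n=V_1\oplus\dots\oplus V_s$ and dilations $\delta_r$. Fix a Euclidean norm $|\cdot|$ on $\n$ for which the layers are orthogonal. Let $\|\cdot\|$ be a norm on $V_1$ within a factor $C_0$ of $|\cdot|$. Let $\rho$ be the associated left-invariant sub-Finsler distance, and write $\rho(g)=\rho(e,g)$. In this subsection, constants depend only on $(N,|\cdot|)$ and $C_0$. We use the ball-box estimates
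\begin{equation}\label{eq:ballbox}
  \rho(\exp Y)\asymp\max_i|Y_i|^{1/i},
  \qquad
  \rho(\exp Y,\exp Y')\le C|Y-Y'|^{1/s},
\end{equation}
the second for $Y,Y'$ in a bounded set. Put $\cB:=\{Y\in\n:\rho(\exp Y)\le1\}$.

Let $\m\subset\n$ be an ideal of codimension $k$. The group $N_\m:=N/\exp\m$ carries the geodesic quotient distance
\[
  \rho_\m(\exp Y)=\min_{Z\in\m}\rho\bigl(\exp(Y+Z)\bigr).
\]
In exponential coordinates, its closed ball $B_\m(r)$ is the image of $\delta_r\cB$ in $\n/\m$. The map $\delta_{1/r}$ induces an isometry
\begin{equation}\label{eq:rescale}
  r^{-1}B_\m(r)\simeq B_{\delta_{1/r}\m}(1).
\end{equation}
If $\m$ is graded, then $N_\m$ is a sub-Finsler Carnot group.

Choose a decomposable form $\omega\in\bigwedge^k\n^*$ of norm one with kernel $\m$. It defines a Haar measure on $N_\m$. Let $v_\m(r)$ be the measure of $B_\m(r)$, and put $\Psi(\m):=v_\m(1)$. Decompose $\omega=\sum_q\omega_q$ with $\delta_r^*\omega_q=r^q\omega_q$, and set
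\[
  w_\m(r):=|\delta_r^*\omega|=\Bigl(\sum_q|\omega_q|^2r^{2q}\Bigr)^{1/2},
  \qquad
  q_\m(r):=\frac{r\,w_\m'(r)}{w_\m(r)}.
\]

\begin{lemma}[Volume of model balls]\label{lem:volume}
For every ideal $\m$ and every $r>0$,
\begin{equation}\label{eq:volume}
  v_\m(r)=w_\m(r)\,\Psi(\delta_{1/r}\m),
  \qquad C^{-1}\le\Psi\le C,
\end{equation}
and
\begin{equation}\label{eq:annulus}
  v_\m\bigl((1+\varepsilon)r\bigr)\le(1+C\varepsilon^\alpha)\,v_\m(r),
  \qquad0<\varepsilon\le1.
\end{equation}
\end{lemma}

\begin{proof}
The isomorphism $\n/\delta_{1/r}\m\to\n/\m$ induced by $\delta_r$ sends the unit ball onto $B_\m(r)$. It pulls $\omega$ back to a form of norm $w_\m(r)$, which gives the identity. The number $\Psi(\m)$ is the volume of the orthogonal projection of $\cB$ onto $\m^\perp$, and $\cB$ lies between two fixed Euclidean balls. This proves \eqref{eq:volume}, and hence $v_\m(2r)\le Cv_\m(r)$.

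In a geodesic space with a doubling measure, the annulus $B(x,r)\setminus B(x,(1-\varepsilon)r)$ carries at most a fraction $C\varepsilon^\alpha$ of the measure of $B(x,r)$. The constants depend only on the doubling constant \cite[Corollary~2.2]{Buckley}. This gives \eqref{eq:annulus}.
\end{proof}

\begin{lemma}[Stability under a change of ideal]\label{lem:stability}
Let $\m,\m'$ be ideals of the same codimension, defined by unit forms $\omega,\omega'$. Then
\[
  |\Psi(\m)-\Psi(\m')|+\GH\bigl(B_\m(1),B_{\m'}(1)\bigr)
  \le C|\omega-\omega'|^\alpha.
\]
\end{lemma}

\begin{proof}
We may assume that $\eta:=|\omega-\omega'|$ is small. There is an orthogonal map $U$ of $\n$ with $U\m=\m'$ and $|U-I|\le C\eta$. Let $\Pi,\Pi'$ be the orthogonal projections onto $\m^\perp,\m'^\perp$. By \eqref{eq:ballbox},
\begin{equation}\label{eq:rotate}
  U\Pi\cB=\Pi'U\cB\subset\Pi'\delta_{1+C\eta^{1/s}}\cB.
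\end{equation}
Thus $\Psi(\m)\le v_{\m'}(1+C\eta^{1/s})$. The volume estimate follows from \eqref{eq:annulus} and symmetry.

If $\rho(\exp Y)\le2$, the vector $Z\in\m$ realizing $\rho_\m(\exp Y)$ is bounded. Replacing it by $UZ\in\m'$ gives $\rho_{\m'}(\exp Y)\le\rho_\m(\exp Y)+C\eta^{1/s}$, and the same holds with $\m,\m'$ exchanged. Both unit balls are images of $\exp\cB$. This defines a correspondence between them of distortion at most $C\eta^{1/s}$.
\end{proof}

The bounds \eqref{eq:counts} come from a monotone quantity. Put
\[
  \kappa(0):=0,\qquad\kappa(k):=1+\tfrac12k(k-1)\quad(k\ge1).
\]
Then $\kappa(k)-\kappa(k-1)=\max(k-1,1)$ bounds the step of every nilpotent Lie algebra of dimension $k$.

\begin{lemma}[Monotonicity of the defect]\label{lem:defect}
Let $\m\subset\m'$ be ideals of codimensions $k\ge k'$, and let $r\le r'$. Then
\[
  0\le\kappa(k')-q_{\m'}(r')\le\kappa(k)-q_\m(r).
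\]
\end{lemma}

\begin{proof}
The function $\log w_\m$ is convex in $\log r$, so $q_\m$ is nondecreasing and we may take $r=r'$. Since $\n$ is nilpotent, $\m$ and $\m'$ are joined by a chain of ideals with one-dimensional quotients. For the second inequality we may therefore assume that $k'=k-1$.

Let $\mathcal E_r\subset\n/\m$ be the image of $\delta_r\{|Y|\le1\}$. As in Lemma~\ref{lem:volume}, this ellipsoid has volume proportional to $w_\m(r)$, and its image in $\n/\m'$ has volume proportional to $w_{\m'}(r)$. Hence $w_\m(r)/w_{\m'}(r)$ is a constant multiple of the length of $\mathcal E_r\cap(\m'/\m)$.

Put $i=\kappa(k)-\kappa(k-1)$. The layers of degree greater than $i$ lie in $\m$, so $\mathcal E_{tr}\subset t^i\mathcal E_r$ for $t\ge1$. Taking logarithmic derivatives gives $q_\m(r)-q_{\m'}(r)\le i$, as required. The first inequality is the second one applied to $\m'\subset\n$.
\end{proof}

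\subsection{Lifting a graph}

From now on $K\ge1$ is fixed, and constants depend only on $K$. If $\Lambda\subset N$ is a lattice and $M$ is a normal subgroup of $\Lambda$, write
\[
  \rho_M(g):=\min_{z\in M}\rho(gz),
  \qquad
  \beta_M(r):=\#\{gM\in\Lambda/M:\rho_M(g)\le r\}.
\]

\begin{proposition}[Carnot lift]\label{prop:lift}
There are an integer $n_0$ and a finite list of Carnot groups $N$, each with a lattice $\Lambda_1$, with the following property. Let $X$ be a vertex-transitive graph with $\beta(5n)\le K\beta(n)$ for some integer $n\ge n_0$. Then there are a pair $(N,\Lambda_1)$ in the list, a norm on $V_1$ within a factor $C$ of $|\cdot|$, a lattice $\Lambda\supset\Lambda_1$, a normal subgroup $M\lhd\Lambda$, numbers $h\in[n,Cn]$ and $b>0$, and a map $x:\Lambda\to X$ with $Ch$-dense image, such that
\begin{gather}
  \bigl|h^{-1}d_X(x(g),x(g'))-\rho_M(g^{-1}g')\bigr|
  \le C\bigl(1+\rho_M(g^{-1}g')\bigr)^{1-\alpha},
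  \label{eq:liftdist}\\
  b\,\beta_M(r-Cr^{1-\alpha})\le\beta(hr)\le b\,\beta_M(r+Cr^{1-\alpha})
  \label{eq:liftvol}
\end{gather}
for $g,g'\in\Lambda$ and $r\ge1$. Moreover,
\begin{equation}\label{eq:doubling}
  \beta(2r)\le C\beta(r),\qquad r\ge n.
\end{equation}
\end{proposition}

The proof is in Appendix~\ref{app:lift}. We fix these data for the rest of the section. Since $\Lambda$ contains $\Lambda_1$, it is $C$-dense in $N$.

\subsection{Trapping estimate}

For $r\ge1$, let $\m(r)$ be the ideal of $\n$ generated by
\[
  \{\log z:z\in M,\ \rho(z)\le r\}.
\]
It increases with $r$, and $M$ is discrete. Hence it takes at most $1+\dim\n$ values $\m_0\subsetneq\m_1\subsetneq\cdots$, on consecutive intervals $[\lambda_i,\lambda_{i+1})$. Here $\lambda_0=1$ and the last interval is unbounded. Put $M_i:=M\cap\exp\m_i$. We write $\gamma_j$ for the terms of the lower central series.

\begin{lemma}[Density of relations]\label{lem:dense}
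Every element of $\exp\m_i$ has the form $zu$ with $z\in M_i$ and $\rho(u)\le C\lambda_i$.
\end{lemma}

\begin{proof}
Fix a finite symmetric generating set of $\Lambda_1$. Conjugate the elements $z\in M$ with $\rho(z)\le\lambda_i$ by all words of length at most $l$ in these generators, and let $W_l$ be the span of the logarithms of the conjugates. Then $W_l=W_{l+1}$ for some $l\le\dim\n$. This subspace is invariant under $\Ad y$ for every generator $y$, and hence under $\ad(\log y)=\log\Ad y$. It is therefore an ideal, and it equals $\m_i$.

Thus $\m_i$ is spanned by logarithms of elements of $M_i$ of length at most $C\lambda_i$. Among the $j$-fold commutators of these elements, choose $c_1,c_2,\ldots$ whose logarithms form a basis of $\gamma_j\m_i/\gamma_{j+1}\m_i$. They lie in $M_i$, and \eqref{eq:ballbox} gives $\rho(c_a^t)\le C\lambda_i$ for $0\le t\le1$. Every element of $\exp\gamma_j\m_i$ can be written as
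\[
  \Bigl(\prod_ac_a^{l_a}\Bigr)\,g\,\Bigl(\prod_ac_a^{t_a}\Bigr),
  \qquad l_a\in\Z,\quad0\le t_a<1,\quad g\in\exp\gamma_{j+1}\m_i.
\]
The lemma follows by descending induction on $j$.
\end{proof}

\begin{proposition}[Trapping by model balls]\label{prop:trap}
There are $b_i>0$ such that, for $C\lambda_i\le r\le\lambda_{i+1}/C$,
\[
  \left|\log\frac{\beta(hr)}{b_iv_{\m_i}(r)}\right|
  +\GH\bigl((hr)^{-1}B(hr),\,r^{-1}B_{\m_i}(r)\bigr)
  \le C(\lambda_i/r)^\alpha.
\]
\end{proposition}

\begin{proof}
Let $g\in\Lambda$. An element $z\in M$ realizing $\rho_M(g)$ satisfies $\rho(z)\le2\rho(g)$. Therefore
\begin{equation}\label{eq:same}
  \rho_M(g)=\rho_{M_i}(g)\qquad\text{if }2\rho(g)<\lambda_{i+1}.
\end{equation}
For the same reason, $\beta_M(r)=\beta_{M_i}(r)$ when $2r<\lambda_{i+1}$. By Lemma~\ref{lem:dense},
\begin{equation}\label{eq:fibre}
  \rho_{\m_i}(g)\le\rho_{M_i}(g)\le\rho_{\m_i}(g)+C\lambda_i,
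  \qquad g\in\Lambda.
\end{equation}

By \eqref{eq:fibre}, the image $\bar\Lambda$ of $\Lambda$ in $N_{\m_i}$ is discrete, and $\Lambda/M_i\to\bar\Lambda$ has finite kernel. The lattice $\bar\Lambda$ has a fundamental domain in $B_{\m_i}(C)$. Hence its covolume times $|\bar\Lambda\cap B_{\m_i}(r)|$ lies between $v_{\m_i}(r-C)$ and $v_{\m_i}(r+C)$. Using \eqref{eq:fibre} again, we find $b_i'>0$ with
\begin{equation}\label{eq:trap}
  b_i'\,v_{\m_i}(r-C\lambda_i)\le\beta_M(r)\le b_i'\,v_{\m_i}(r+C),
  \qquad C\lambda_i<r<\lambda_{i+1}/2.
\end{equation}
Put $\varepsilon=(\lambda_i/r)^\alpha$. Then $\lambda_i\le\varepsilon r$ and $r^{1-\alpha}\le\varepsilon r$. By \eqref{eq:liftvol} and \eqref{eq:trap}, $\beta(hr)/(bb_i')$ lies between the two numbers $v_{\m_i}((1\pm C\varepsilon)r)$. Now \eqref{eq:annulus} gives the volume estimate.

For the distances, send each $g\in\Lambda$ with $\rho(g)\le2r$ both to $x(g)\in h^{-1}X$ and to its class in $N_{\m_i}$. By \eqref{eq:liftdist}, \eqref{eq:same} and \eqref{eq:fibre}, the two resulting pseudodistances differ by at most $C\varepsilon r$. In each space, every point of the ball of radius $r$ about the image of $e$ is within $C$ of the image of such a $g$. Also, in each space every point at distance at most $r+C\varepsilon r$ from the center is within $C\varepsilon r+1$ of that ball, as one sees by following a geodesic. The two balls are therefore at Gromov--Hausdorff distance at most $C\varepsilon r$.
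\end{proof}

\section{Uniform asymptotics}\label{sec:tame}

\begin{theorem}[Uniform asymptotics under doubling]\label{thm:main}
For every $K\ge1$ there are $n_0,C,\alpha>0$ with the following property. Let $X$ be a vertex-transitive graph with $\beta(5n)\le K\beta(n)$ for some integer $n\ge n_0$. Then \eqref{eq:main} holds for some scales $n=r_0<\dots<r_{\ell+1}=\infty$ with $\ell\le C$, some $a_j>0$, and some sub-Finsler Carnot groups $\G_j$ of dimension $k_j\le C$ and homogeneous dimension $q_j$.

The sequences $k_j$ and $e_j:=\kappa(k_j)-q_j$ are nonnegative and nonincreasing, and at each step at least one of them decreases.
\end{theorem}

By Proposition~\ref{prop:trap}, it remains to control the dependence of $B_\m(r)$ on $r$, uniformly in $\m$.

\subsection{Tame geometry}

We need two facts about semialgebraic sets. The second is used only in step two.

\begin{theorem}[\L ojasiewicz inequality]\label{thm:loj}
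Let $\mathcal Z$ be a compact semialgebraic set, and let $f:\mathcal Z\to[0,\infty)$ be continuous and semialgebraic. There are $C,\alpha>0$ such that every $z$ with $f(z)\le1/C$ lies within $Cf(z)^\alpha$ of a zero of $f$.
\end{theorem}

\begin{proof}
If $f$ has no zero, it is bounded below by a positive number. Otherwise apply \cite[Corollary~2.6.7]{BCR} to $f$ and the distance to its zero set.
\end{proof}

\begin{lemma}[Neighborhoods of projections]\label{lem:tube}
Let $\cB$ be a compact semialgebraic subset of a Euclidean space. There is $C$ such that, for every orthogonal projection $\Pi$ of rank $k$ and every $0<\varepsilon\le1$, the $\varepsilon$-neighborhood of $\Pi\cB$ in the range of $\Pi$ has volume at most $\vol_k(\Pi\cB)+C\varepsilon$.
\end{lemma}

\begin{proof}
In orthonormal coordinates on the range, the sets $\Pi\cB$ are fibers of one semialgebraic set, by the Tarski--Seidenberg theorem. Each is thus described by sign conditions on boundedly many polynomials of bounded degree. Its boundary lies in the zero set of the product of those polynomials that are not identically zero. By \cite{Wongkew}, the $\varepsilon$-neighborhood of such a zero set has volume at most $C\varepsilon$ inside a fixed ball.
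\end{proof}

\subsection{The curve of rescaled ideals}

\begin{proposition}[Non-oscillation of the models]\label{prop:model}
In the setting of Subsection~\ref{sub:quotients}, let $\m$ be an ideal of codimension $k$. Then $(0,\infty)$ can be cut into at most $C$ consecutive intervals, labelled by strictly increasing integers $q$, with the following property. If an interval has endpoints $0\le t<t'\le\infty$ with $t'\ge Ct$, there are $a>0$ and a sub-Finsler Carnot group $\G$, of dimension $k$ and homogeneous dimension $q$, such that on this interval
\[
  |q_\m(r)-q|+\left|\log\frac{v_\m(r)}{ar^q}\right|
  +\GH\bigl(r^{-1}B_\m(r),B_\G\bigr)
  \le C\left(\frac tr+\frac r{t'}\right)^\alpha.
\]
\end{proposition}

\begin{proof}
Cut $(0,\infty)$ according to which monomial $|\omega_q|r^q$ is largest. The exponent of the largest monomial increases with $r$. Fix one interval, and put $\eta(r)=t/r+r/t'$. Comparison at the endpoints gives
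\[
  \frac{|\omega_p|r^p}{|\omega_q|r^q}\le\frac tr\quad(p<q),
  \qquad
  \frac{|\omega_p|r^p}{|\omega_q|r^q}\le\frac r{t'}\quad(p>q).
\]
Let $\omega(r):=\delta_r^*\omega/w_\m(r)$, a unit form defining $\delta_{1/r}\m$, and let $u:=\omega_q/|\omega_q|$. We obtain
\begin{equation}\label{eq:newton}
  |q_\m(r)-q|+\left|\log\frac{w_\m(r)}{|\omega_q|r^q}\right|+|\omega(r)-u|
  \le C\eta(r).
\end{equation}

The form $u$ need not define an ideal. Let $\mathcal Z$ be the compact semialgebraic set of unit decomposable $k$-forms whose kernel is an ideal. Let $f:\mathcal Z\to[0,\infty)$ be the distance to the space of forms of weight $q$. Only finitely many pairs $(k,q)$ occur, so Theorem~\ref{thm:loj} applies with uniform constants.

We have $\omega(r)\in\mathcal Z$ and $f(\omega(r))\le C\eta(r)$. The hypothesis $t'\ge Ct$ makes $\inf\eta$ small. Hence $f$ has zeros, and a zero $\omega^*$ nearest to $u$ satisfies $|u-\omega^*|\le C(\inf\eta)^\alpha$. Consequently
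\[
  |\omega(r)-\omega^*|\le C\eta(r)^\alpha
\]
on the whole interval.

Since $\delta_r^*\omega^*=r^q\omega^*$, the kernel $\m^*$ of $\omega^*$ is a graded ideal, and $\G:=N_{\m^*}$ has homogeneous dimension $q$. Put $a=|\omega_q|\Psi(\m^*)$. The estimate follows from \eqref{eq:rescale}, \eqref{eq:volume}, \eqref{eq:newton} and Lemma~\ref{lem:stability}.
\end{proof}

\begin{remark}[Nilpotent Lie groups]
Every simply connected nilpotent Lie group with a left-invariant sub-Finsler metric has the form $N_\m$, where $N$ is free nilpotent over the horizontal space. By John's theorem, $C_0$ can be bounded in terms of the dimension. Proposition~\ref{prop:model} therefore applies to all such groups, with constants depending only on their dimension.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Cut each $[\lambda_i,\lambda_{i+1}]$ at the points given by Proposition~\ref{prop:model} for $\m_i$. This divides $[1,\infty)$ into at most $C$ intervals. Call such an interval $[t,t']$ \emph{long} if $t'\ge C_1t$, where $C_1$ is a sufficiently large constant. List the long intervals in order as $[t_j,t_j']$, $0\le j\le\ell$. The last one is unbounded.

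Propositions~\ref{prop:trap} and~\ref{prop:model} give $a_j,q_j,\G_j$ for which the left side of \eqref{eq:main} is at most
\[
  C\left(\frac{ht_j}r+\frac r{ht_j'}\right)^\alpha
  \qquad\text{when }Cht_j\le r\le ht_j'/C.
\]
This range is nonempty if $C_1$ is large. Put $r_0=n$ and $r_j=ht_j$ for $1\le j\le\ell$. There are boundedly many intervals that are not long, so $r_j\asymp ht_j$ and $r_{j+1}\asymp ht_j'$. Thus \eqref{eq:main} holds on the displayed range. Every other point of $[r_j,r_{j+1}]$ lies within a bounded factor both of that range and of an endpoint. There the left side of \eqref{eq:main} is bounded, by \eqref{eq:doubling}, and it suffices to enlarge $C$.

The ideals $\m_i$ increase, so $k_j$ is nonincreasing. If $C_1$ is large, each long interval contains a point where the slope $q_{\m_i}$ differs from $q_j$ by less than $1/2$. Lemma~\ref{lem:defect}, applied at these points, gives $-\frac12<e_j$ and $e_{j+1}<e_j+1$. Since the $e_j$ are integers, they are nonnegative and nonincreasing. Finally, if $k_{j+1}=k_j$, the two intervals belong to the same ideal. Then $q_{j+1}>q_j$, so $e_{j+1}<e_j$.
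\end{proof}

\begin{proof}[Proof of Theorem~A]
Put $K=5^{d+1}$, let $n_0$ be as in Theorem~\ref{thm:main}, and set $\theta(r)=\beta(r)/r^{d+1}$. If $c$ is small, the hypothesis forces $n\ge n_0$. Let $m$ be the first term of $n_0,5n_0,25n_0,\ldots$ for which $5m>n$ or $\theta(5m)\le\theta(m)$. Then $m\le n$ and $\theta(m)\ge\theta(n_0)$, so
\begin{equation}\label{eq:drop}
  \theta(n)\le c\,\theta(1)\le c\,n_0^{d+1}\theta(m).
\end{equation}
If $5m>n$, then $\theta(n)\ge\theta(m)/K$, which contradicts \eqref{eq:drop} for small $c$. Hence $\beta(5m)\le K\beta(m)$, and Theorem~\ref{thm:main} applies at the scale $m$.

Suppose that $q_j\ge d+1$ whenever $r_j\le n$. Then \eqref{eq:main} gives $\theta(n)\ge\theta(m)/C$, again contradicting \eqref{eq:drop} for small $c$. So $k_j\le q_j\le d$ for some $j$ with $r_j\le n$, and all later groups have dimension at most $d$. Discard the ranges before the last one that starts at or below $n$, and move the left endpoint of that one to $n$. This only weakens \eqref{eq:main}. After renumbering, $k_0\le d$ and
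\[
  e_0\le\kappa(k_0)-k_0\le\tfrac12(d-1)(d-2).
\]
The integer $k_j+e_j$ decreases at each step, so $\ell\le k_0+e_0\le\kappa(d)$. Finally,
\[
  q_{j+1}-q_j=(e_j-e_{j+1})-\bigl(\kappa(k_j)-\kappa(k_{j+1})\bigr),
\]
and both brackets are nonnegative. A fall therefore requires $k_{j+1}<k_j$, and the rises sum to at most $e_0$. This proves \eqref{eq:counts}.
\end{proof}

\subsection{Groups of step at most two}

\begin{theorem}[Linear error in step two]\label{thm:two}
Let $X$ be the Cayley graph of a nilpotent group of step at most two, with respect to $p$ generators and their inverses. Then the conclusion of Theorem~\ref{thm:main} holds with $n=1$ and constants depending only on $p$. The $a_j$ can be chosen so that
\[
  \left|\log\frac{\beta(r)}{a_jr^{q_j}}\right|
  \le C\left(\frac{r_j}r+\frac r{r_{j+1}}\right),
  \qquad r_j\le r\le r_{j+1}.
\]
\end{theorem}

The exponent one is optimal already for $\Z^2$.

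\begin{proof}
Write the group as $\Lambda/M$, where $\Lambda$ is free nilpotent of step two on $y_1,\dots,y_p$. Let $N$ be its Malcev completion. Give $V_1$ the $\ell^1$ norm in the basis $(\log y_i)$. We use two results of Stoll \cite{Stoll}, with constants depending on $p$. First, word length on $\Lambda$ differs from $\rho$ by a bounded amount. Second, every $g\in N$ is a product of boundedly many real powers of the $y_i$, whose exponents have absolute values summing to $\rho(g)$.

The first result gives the data of Proposition~\ref{prop:lift} with $n=h=b=1$ and $\alpha=1$. The doubling bound follows for large $r$ as in Step~5 of the appendix, and for bounded $r$ from $\beta(r)\le(2p+1)^r$. The proof of Theorem~\ref{thm:main} therefore applies.

The second result shows that $\cB$ is a finite union of polynomial images of polytopes, so it is semialgebraic. The set $\delta_{1+\varepsilon}\cB$ lies in the $C\varepsilon$-neighborhood of $\cB$. Lemma~\ref{lem:tube}, applied to the projection along $\delta_{1/r}\m$, thus gives \eqref{eq:annulus} with $\alpha=1$. By \eqref{eq:trap}, the volume estimate of Proposition~\ref{prop:trap} also holds with $\alpha=1$.

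Likewise, the set $U\Pi\cB=\Pi'U\cB$ in \eqref{eq:rotate} lies in the $C\eta$-neighborhood of $\Pi'\cB$. Hence $|\Psi(\m)-\Psi(\m')|\le C|\omega-\omega'|$. For $r,r'$ in one interval of Proposition~\ref{prop:model}, estimate \eqref{eq:newton} now gives
\[
  |\Psi(\delta_{1/r}\m)-\Psi(\delta_{1/r'}\m)|\le C\bigl(\eta(r)+\eta(r')\bigr).
\]
Let $r'$ run through a minimizing sequence for $\eta$ along which $\Psi(\delta_{1/r'}\m)$ converges, say to $\Psi_*$. With $a=|\omega_q|\Psi_*$ we get $|\log(v_\m(r)/ar^q)|\le C\eta(r)$. Inserting the two linear estimates in the proof of Theorem~\ref{thm:main} gives the result.
\end{proof}

\section{Sharpness of the counts}\label{sec:examples}

Suppose that, along a family of graphs, $\beta(r)$ is uniformly comparable to a multiple of $r^q$ on ranges above $n$ whose ratio tends to infinity. Then $q$ must eventually occur among the $q_j$ of Theorem~A. Successive ranges of this kind force their exponents to occur in the same order.

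\subsection{Falls and total rise}

The product of cycles of lengths $R,R^2,\dots,R^d$ has $\beta(r)\asymp\prod_i\min(r,R^i)$. It satisfies the hypothesis of Theorem~A for a fixed large $n$. As $R\to\infty$, its degree falls $d$ times.

For the rises we use a construction from \cite{Tao,TT24}. Take a stratified Lie algebra of dimension $k\le d$ with a rational graded basis $(Z_a)$, where $Z_a$ has weight $w_a$. After multiplying the basis by an integer, $\Lambda:=\exp(\sum_a\Z Z_a)$ is a group. Put
\[
  S:=\Bigl\{\exp\sum_ax_aZ_a:x_a\in\Z,\ |x_a|\le L^{w_a^2}\Bigr\}.
\]
A bracket term of weight $w=w_{a_1}+\dots+w_{a_i}$ with $i\ge2$ satisfies $\sum_jw_{a_j}^2<w^2$. Hence, in the coordinates $x_a/L^{w_a^2}$, the group law tends to addition on bounded sets as $L\to\infty$. On any given range $1\le r\le n'$, and for large $L$, it follows that $|S^r|\asymp r^k|S|$ and that $S^r$ is covered by $C_kr^k$ translates of $S$.

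The covering passes to quotients. So, for fixed large $n$ and all large $L$, every quotient of $\Lambda$ satisfies the hypothesis of Theorem~A. For the standard filiform algebra of dimension $d\ge3$, the degree of $\Lambda$ starts at $d$ and ends at $\kappa(d)$. The total rise is thus $(d-1)(d-2)/2$.

\subsection{Quadratically many rises}

\begin{proposition}[Many separate rises]\label{prop:rises}
Let $m\ge2$ and $d\ge3m+1$. There are Cayley graphs satisfying the hypothesis of Theorem~A for which $q_{j+1}>q_j$ must hold for at least $\lfloor m^2/4\rfloor$ indices $j$.
\end{proposition}

\begin{proof}
Consider the algebra with basis $Y_0,\dots,Y_{2m},W_1,\dots,W_m$ and nonzero brackets
\[
  [Y_0,Y_i]=Y_{i+1}\quad(1\le i<2m),
  \qquad
  [Y_i,Y_{2j+1-i}]=(-1)^iW_j\quad(1\le i\le2j\le2m).
\]
The only Jacobi identities to check are $[Y_{i+1},Y_{i'}]+[Y_i,Y_{i'+1}]=0$ for $i+i'=2j$, and these hold by the choice of signs. The algebra is stratified, with first layer spanned by $Y_0,Y_1$. Each $W_j$ is central of weight $2j+1$. Rescale the basis and fix $\Lambda,S$ as above.

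Let $p=\lfloor m/2\rfloor$, and let $\tau$ be a large integer. Let $\m\subset\operatorname{span}(W_j)$ be the kernel of the $p\times m$ matrix $D=(\tau^{2maj-j^2})_{a,j}$. For $J=\{j_1<\dots<j_p\}$, the diagonal term dominates the minor $\det D_J$ as $\tau\to\infty$, by the rearrangement inequality. By \eqref{eq:volume}, $v_\m(t)$ is comparable, uniformly in $\tau$, to a multiple of
\[
  t^{q_*}\max_J|\det D_J|\,t^{2(j_1+\dots+j_p)},
\]
where $q_*$ is a fixed integer. For $t=\tau^\sigma$, the dominant $J$ minimizes $\sum_a(j_a-\sigma-ma)^2$.

Take $\sigma=j-mb$ with $1\le b\le p$ and $b\le j\le m-p+b$. Since $a\le j_a\le m-p+a$ for every $a$, the unique minimizer is
\[
  j_a=a\quad(a<b),\qquad j_b=j,\qquad j_a=m-p+a\quad(a>b).
\]
It remains the minimizer for nearby $\sigma$. These sets give $p(m-p)+1$ different values of $\sum_aj_a$. Thus $v_\m$ shows that many degrees, in increasing order, on ranges whose ratio tends to infinity with $\tau$.

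For a large integer $R$, let $M:=\Lambda\cap\exp\delta_R\m$. It contains $\exp\delta_R(Z/R)$ for every integer vector $Z\in\m$, so it is $o(R)$-dense in $\exp\delta_R\m$ as $R\to\infty$. The word metric of $S$ is quasi-isometric to a Carnot metric. The count leading to \eqref{eq:trap} therefore shows that, in $\Lambda/M$, the function $\beta(Rt)$ is comparable to a multiple of $v_\m(t)$. This holds on any given compact range of $t>0$ once $R$ is large, with constants independent of $\tau$ and $R$. Hence the degree rises at least $p(m-p)=\lfloor m^2/4\rfloor$ times.
\end{proof}

\section{Further directions}

Two quantitative questions are not settled here.

\subsection{The exponent in higher step}

Our $\alpha$ is not explicit. Losses occur in the comparison of word length with $\rho$, in the annular estimate \eqref{eq:annulus}, in Lemma~\ref{lem:stability}, and in Theorem~\ref{thm:loj}. In step two, Stoll's results and Lemma~\ref{lem:tube} avoid these losses for the volume. We do not know whether, in higher step, the best uniform exponent equals the best exponent valid for each fixed group.

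\subsection{The exact number of rises}

Theorem~A and Proposition~\ref{prop:rises} place the largest number of rises between $(\frac1{36}+o(1))d^2$ and $\frac12(d-1)(d-2)$. To attain the upper bound, the degree would have to rise by exactly one each time. We have not determined the leading constant.

\appendix
\section{Uniform Carnot lift}\label{app:lift}

We prove Proposition~\ref{prop:lift} from two published structure theorems. The comparison of metrics in Step~4 follows the method of \cite{Pansu,BLD}. The norm in Step~3 is the usual cycle norm of a periodic graph; compare \cite{KS}. The point is to carry out these arguments inside a fixed Lie group, so that the constants are uniform.

\begin{theorem}[Tessera--Tointon \cite{TT21}]\label{thm:TT}
For every $K$ there are $n_0,C$ with the following property. Let $X$ be a vertex-transitive graph with $\beta(3n)\le K\beta(n)$ for some $n\ge n_0$. Then $\operatorname{Aut}X$ has a normal subgroup $H$ with orbits of diameter at most $Cn$, such that the image of $\operatorname{Aut}X$ in $\operatorname{Aut}(X/H)$ has finite vertex stabilizers and has a normal nilpotent subgroup of step and index at most $C$.
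\end{theorem}

A \emph{$K$-approximate group} is a finite symmetric set $A\ni e$ such that $K$ left translates of $A$ cover $A^2$. In a nilpotent group, the \emph{nilprogression} with generators $u_1,\dots,u_p$ and integer lengths $L_1,\dots,L_p\ge1$ is the set of words in which $u_i$ and $u_i^{-1}$ together occur at most $L_i$ times.

\begin{theorem}[Tointon \cite{Tointon}]\label{thm:Tointon}
Let $A$ be a $K$-approximate group in a nilpotent group of step $s$. There are a subgroup $H$ normalized by $A$ and a nilprogression $P$ with at most $C$ generators such that $A\subset HP\subset A^C$, where $C=C(K,s)$.
\end{theorem}

We also need a standard property of nilprogressions, in the following form.

\begin{lemma}[Bounded generation]\label{lem:generation}
Let $N$ be the Malcev completion of the free nilpotent group of step $s$ on finitely many generators $y_j$. For integers $L_j\ge1$, let $\Lambda$ be the group generated by
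\[
  Q:=\{y_j^{\,l/L_j}:l\in\Z,\ |l|\le L_j\}.
\]
For every compact $\Omega\subset N$ there is $C$, independent of the $L_j$, with $\Lambda\cap\Omega\subset Q^C$.
\end{lemma}

\begin{proof}
We treat $\Lambda\cap\Omega\cap\gamma_iN$, for all compact $\Omega$, by descending induction on $i$. The group $\Lambda$ is free nilpotent on the $y_j^{1/L_j}$. By Hall's basis theorem, the image of $\Lambda\cap\gamma_iN$ in $\gamma_i\n/\gamma_{i+1}\n$ has a $\Z$-basis of vectors $Z/(L_{j_1}\cdots L_{j_i})$. Here $Z$ runs over the basic brackets of length $i$, and $\log y_{j_1},\dots,\log y_{j_i}$ are the letters of $Z$.

By mixed-radix expansion, an integer of absolute value at most $CL_{j_1}\cdots L_{j_i}$ is a sum of boundedly many products $l_1\cdots l_i$ with $|l_a|\le L_{j_a}$. Each such product is the coefficient of a group commutator of the elements $y_{j_a}^{\,l_a/L_{j_a}}\in Q$. Multiplication by boundedly many elements of $Q$ therefore moves our element into $\gamma_{i+1}N$. It stays in a fixed compact set, because $Q$ does.
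\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Call a surjection of metric spaces \emph{negligible} if its fibers have equal finite cardinality and it changes distances by at most $Cn$. Such a map preserves the growth function up to a constant factor and a shift of the radius by $Cn$. It therefore does not affect \eqref{eq:liftdist} or \eqref{eq:liftvol}.

\medskip\noindent\textbf{Step 1 (Reduction to a nilprogression).}
A subset of $B(4n)$ with mutual distances greater than $2n$ has at most $K$ points. So $K$ balls of radius $2n$ cover $B(4n)$.

Let $H$ be given by Theorem~\ref{thm:TT}, let $G$ be the group acting on $X/H$, and let $G_1$ be its nilpotent subgroup, of step at most $s$. Fix $o\in X/H$ and put $S=\{g\in G:d(o,go)\le1\}$. Then $S^l=\{g:d(o,go)\le l\}$ for $l\ge1$. The maps $X\to X/H\leftarrow G$ are negligible, and $S^{2n}$ is a $K$-approximate group.

Take $n_0$ larger than the bound on $[G:G_1]$. Then $S^n$ contains a transversal $T\ni e$ of $G_1$, and $A_1:=S^{4n}\cap G_1$ generates $G_1$ by Schreier's lemma. The set $S^{8n}$ is covered by $K^3$ translates of $S^{2n}$, and each of these meets $G_1$ inside a translate of $A_1$. So $A_1$ is a $K^3$-approximate group. Theorem~\ref{thm:Tointon} gives $H_1\lhd G_1$ and a nilprogression $P\subset G_1$ with $A_1\subset H_1P\subset S^{Cn}$.

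The normal closure of $H_1$ in $G$ is the product of its conjugates by $T$, so it lies in $S^{Cn}$. The quotient map by this closure is negligible, and we pass to the quotient. We may now assume that
\[
  T\subset S^n\subset TP,\qquad P\subset S^{Cn}.
\]
Let $u_1,\dots,u_p$ and $L_1,\dots,L_p$ be the generators and lengths of $P$.

\medskip\noindent\textbf{Step 2 (A fixed Lie group).}
Let $F$ be the free group on letters $\tau_t$ $(t\in T)$ and $\xi_1,\dots,\xi_p$. Map it onto $G$ by $\tau_t\mapsto t$ and $\xi_i\mapsto u_i$, and let $F'$ be the preimage of $G_1$. Up to relabelling, only finitely many pairs $(F,F')$ occur. The map factors through $\Gamma_1:=F/\gamma_{s+1}F'$, which contains the free nilpotent group $\Lambda_1:=F'/\gamma_{s+1}F'$ with finite index.

Let $N$ be the Malcev completion of $\Lambda_1$. Then $\Gamma_1$ is a lattice in the Lie group
\[
  \mathsf G:=(N\rtimes\Gamma_1)/\{(g^{-1},g):g\in\Lambda_1\},
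\]
whose identity component is $N$. A maximal compact subgroup $\Phi$ is finite, and $\mathsf G=N\rtimes\Phi$. Choose a $\Phi$-invariant complement $V_1$ of $[\n,\n]$. Since $\n$ is free nilpotent, $V_1$ is the first layer of a $\Phi$-invariant stratification. We make these choices once for each pair $(F,F')$.

By the Reidemeister--Schreier procedure, $F'$ has a free basis $(y_j)$ consisting of words in the $\tau_t$ and of conjugates of the $\xi_i$ by such words. The endomorphism $\tau_t\mapsto\tau_t$, $\xi_i\mapsto\xi_i^{L_i}$ raises each $y_j$ to a positive power $L_j'$ and acts trivially on $F/F'$. It thus induces an automorphism $\sigma$ of $\mathsf G$. Put
\[
  \Gamma:=\sigma^{-1}\Gamma_1\supset\Gamma_1,
  \qquad
  \Lambda:=\sigma^{-1}\Lambda_1\supset\Lambda_1.
\]
Let $\pi:\Gamma\to G$ be $\sigma$ followed by $\Gamma_1\to G$. Its kernel $M$ lies in $\Lambda=\pi^{-1}(G_1)$. The lattice $\Lambda$ is generated by the set $Q$ of Lemma~\ref{lem:generation}, formed with the $L_j'$.

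We have $\pi(\tau_t)=t$ and $\pi(\xi_i^{1/L_i})=u_i$. Hence $\pi$ maps $Q$ and all $\tau_t$ into $S^h$, for a bounded integer multiple $h$ of $n$. Conversely, a word containing at most $L_i$ factors $\xi_i^{\pm1/L_i}$ for each $i$ has bounded length in any fixed left-invariant Riemannian metric on $N$. Since $S^h\subset(TP)^{h/n}$, there is a fixed symmetric compact set $\Omega\subset\mathsf G$, containing $Q$ and the $\tau_t$, with $S^h\subset\pi(\Gamma\cap\Omega)$. Put
\[
  A:=\Gamma\cap\Omega\cap\pi^{-1}(S^h).
\]
This set is symmetric, contains $Q$ and the $\tau_t$, and satisfies $\pi(A)=S^h$. Write $|\cdot|_A$ for its word length.

\medskip\noindent\textbf{Step 3 (The norm).}
Write $g=\nu(g)\phi(g)$ with $\nu(g)\in N$ and $\phi(g)\in\Phi$. Let $\mathrm{ab}(g)\in V_1$ be the first-layer component of $\log\nu(g)$, so that
\[
  \mathrm{ab}(gg')=\mathrm{ab}(g)+\phi(g)\,\mathrm{ab}(g').
\]
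Let $\|\cdot\|$ be the norm with unit ball
\[
  \conv\bigl\{l^{-1}\phi\,\mathrm{ab}(g):\phi\in\Phi,\ 1\le l\le|\Phi|,\ g\in A^l\cap N\bigr\}.
\]
This set is symmetric, $\Phi$-invariant and uniformly bounded, and it contains the basis $(\mathrm{ab}(y_j))$. So $\|\cdot\|$ is within a factor $C$ of $|\cdot|$, and $\rho$ is $\Phi$-invariant. We record three properties.
\begin{enumerate}
\item[(a)] We have $\rho(\nu(g))\le C|g|_A$ on $\Gamma$, and $|g|_A\le C(1+\rho(g))$ on $\Lambda$.
\item[(b)] We have $\|\mathrm{ab}(g)\|\le|g|_A+C$ on $\Gamma$.
\item[(c)] For every $v\in V_1$ there is $g\in\Lambda$ with $|g|_A\le\|v\|+C$ and $|\mathrm{ab}(g)-v|\le C$.
\end{enumerate}

The first part of (a) follows from $A\subset\Omega$. For the second, cut a $\rho$-geodesic into unit pieces, move the interior division points to nearby points of $\Lambda_1$, and apply Lemma~\ref{lem:generation}.

For (b), every word of length at least $|\Phi|$ has a subword $g'\in A^l\cap N$ with $1\le l\le|\Phi|$. Deleting it changes $\mathrm{ab}$ by a vector $\phi\,\mathrm{ab}(g')$, whose norm is at most $l$. Repeat until fewer than $|\Phi|$ letters remain.

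For (c), Carath\'eodory's theorem gives $v=\sum_it_il_i^{-1}\phi_i\,\mathrm{ab}(g_i)$, with boundedly many terms, $t_i\ge0$ and $\sum_it_i=\|v\|$. Choose $\tau_i\in A$ with $\phi(\tau_i)=\phi_i$, and take $g=\prod_i\tau_ig_i^{\lfloor t_i/l_i\rfloor}\tau_i^{-1}$.

\medskip\noindent\textbf{Step 4 (Comparison of metrics).}
Put $\alpha=1/(2s)$. Let $r\ge1$ and $k\le C\sqrt r$. Suppose that $x_i,x_i'\in N$, for $1\le i\le k$, have $\rho$-length at most $C\sqrt r$ and satisfy $|\mathrm{ab}(x_i)-\mathrm{ab}(x_i')|\le C$. Then
\begin{equation}\label{eq:product}
  \rho(x_1\cdots x_k,\,x_1'\cdots x_k')\le Cr^{1-\alpha}.
\end{equation}
Indeed, after applying $\delta_{1/r}$, the logarithms of corresponding factors differ by $O(1/r)$ in every layer. Replace the factors one at a time. All partial products stay in a fixed compact set, so the logarithm of the product moves by $O(k/r)=O(r^{-1/2})$ in total. Now \eqref{eq:ballbox} gives \eqref{eq:product}.

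Let $g\in\Lambda$ have word length $r\ge1$. Cut a shortest word into $O(\sqrt r)$ blocks $g_i$ of length at most $\sqrt r$. Then $g=\prod_ix_i$, where $x_i$ is a $\Phi$-conjugate of $\nu(g_i)$. Apply \eqref{eq:product} with $x_i'=\exp\mathrm{ab}(x_i)$. By (a) and (b),
\[
  \rho(g)\le|g|_A+C|g|_A^{1-\alpha}.
\]

Conversely, let $g\in\Lambda$ satisfy $\rho(g)=r\ge1$. Cut a $\rho$-geodesic into $k=\lceil\sqrt r\,\rceil$ equal pieces, with increments $x_i$. Then $\|\mathrm{ab}(x_i)\|\le r/k$. Choose $x_i'\in\Lambda$ by applying (c) to $\mathrm{ab}(x_i)$. Their product $g'$ has word length at most $r+C\sqrt r$. By \eqref{eq:product} and (a), $|g'^{-1}g|_A\le Cr^{1-\alpha}$. Using (a) also when $\rho(g)<1$, we obtain
\[
  |g|_A\le\rho(g)+C\bigl(1+\rho(g)\bigr)^{1-\alpha},\qquad g\in\Lambda.
\]

\medskip\noindent\textbf{Step 5 (Return to the graph).}
Since $\pi(A)=S^h$, the minimum of $|\cdot|_A$ on $gM$ is $\lceil|\pi(g)|_S/h\rceil$. Minimizing the two inequalities of Step~4 over $gM$ gives
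\[
  \bigl|h^{-1}|\pi(g)|_S-\rho_M(g)\bigr|\le C\bigl(1+\rho_M(g)\bigr)^{1-\alpha}.
\]
The subgroup $G_1=\Lambda/M$ is $n$-dense in $G$, and for $l\ge n$,
\[
  |T|\,|S^{l-n}\cap G_1|\le|S^l|\le|T|\,|S^{l+n}\cap G_1|.
\]
Going back through the negligible maps of Step~1 proves \eqref{eq:liftdist} and \eqref{eq:liftvol}.

In $N$, every ball is covered by boundedly many balls of half its radius. The same then holds in $\Lambda$ and in $\Lambda/M$, so $\beta_M$ is uniformly doubling. Together with \eqref{eq:liftvol}, this gives \eqref{eq:doubling} for $r\ge Ch$. Iterating the covering in Step~1 gives $\beta(2kn)\le K^k\beta(n)$, which handles $n\le r\le Ch$.
\end{proof}

\end{document}
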